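\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}

\title{Time-inhomogeneous random walks on homogeneous spaces\\ of finite or infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $\Lambda$ be an arbitrary discrete subgroup of a non-compact simple Lie group $G$. We consider a random walk on $G/\Lambda$ whose steps are independent, with laws varying arbitrarily in a compact non-degenerate family. We prove that the law of the walk converges, to the Haar measure in finite volume and to zero in infinite volume, if and only if the masses of its atoms tend to zero locally uniformly. In particular, a Zariski dense random walk with an exponential moment on a space of infinite volume escapes to infinity in law from every point with infinite orbit. This extends the equidistribution theorems of Benoist--Quint and B\'enard--He, which concern lattices and identically distributed steps. It also removes the symmetry assumption and the exceptional null set from a theorem of B\'enard for such walks.
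\end{abstract}

\section{Introduction}

Let $G$ be a connected non-compact real Lie group with finite centre and simple Lie algebra $\g$, let $\Lambda\subseteq G$ be a discrete subgroup, and put $X=G/\Lambda$. A subgroup of $G$ is \emph{Zariski dense} if its adjoint image is Zariski dense in $\Ad G$. A probability measure $\mu$ on $G$ is called Zariski dense if the group $\Gamma_\mu$ generated by its support is.

The random walk driven by such a measure is well understood when $\Lambda$ is a lattice and $\mu$ has an exponential moment. Eskin and Margulis \cite{EM} showed that no mass escapes to infinity. Benoist and Quint \cite{BQ1,BQ2,BQ3} proved that the Ces\`aro averages of $\mu^{*n}*\delta_x$ converge to the Haar measure unless $\Gamma_\mu x$ is finite, and B\'enard and He \cite{BH1,BH2} removed the averaging.

Much less is known if either of the two standing assumptions, finite volume and identically distributed steps, is dropped. In \emph{infinite volume}, B\'enard \cite{Be} proved that $\mu^{*n}*\delta_x\to0$ for almost every $x$ if $\mu$ is symmetric; without symmetry he obtained convergence of the Ces\`aro averages for almost every $x$. He needs neither moments nor Zariski density, and he points out that finite orbits obstruct a statement for every $x$. Eskin and Lindenstrauss \cite{EL} classify stationary measures also for non-lattices, but this controls only averages. For \emph{steps with different laws} there is no stationary measure to classify. The growth of the corresponding matrix products has been established by Goldsheid \cite{Go} and by Gorodetski and Kleptsyn \cite{GK}, and special walks attached to iterated function systems are studied in \cite{Sh,Zh}. To our knowledge, it has remained open whether the Benoist--Quint theorem has a non-stationary version, and whether finite orbits are the only obstruction in infinite volume. We answer both questions.

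Write $\|g\|$ for the operator norm of $\Ad g$. We call a set $\M$ of probability measures on $G$ \emph{admissible} if
\begin{enumerate}
\item[(M1)] $\M$ is weakly compact and $\sup_{\mu\in\M}\int\|g\|^\tau\,\mu(dg)<\infty$ for some $\tau>0$;
\item[(M2)] for each $\mu\in\M$, with $S=\supp\mu$, the set $S^{-1}S$ generates a Zariski dense subgroup.
\end{enumerate}
Condition (M2) says that no $\mu\in\M$ is carried by a coset of a proper algebraic subgroup. Let $m_X$ be the invariant probability measure on $X$ if $\Lambda$ is a lattice, and let $m_X:=0$ otherwise. Our main result reads as follows.

\begin{thm}\label{main}
Let $\M$ be admissible, let $\mu_1,\mu_2,\ldots\in\M$, and let $\nu_0$ be a probability measure on $X$. Then $\nu_n:=\mu_n*\cdots*\mu_1*\nu_0$ converges vaguely to $m_X$ if, and only if,
\begin{equation}\label{atoms}
\sup_{y\in\mathcal C}\nu_n(\{y\})\xrightarrow[n\to\infty]{}0\qquad\text{for every compact set }\mathcal C\subseteq X.
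\end{equation}
\end{thm}

Condition \eqref{atoms} is easy to verify in the following two situations.

\begin{cor}\label{cor1}
In the setting of Theorem~\ref{main}, suppose that $\nu_0$ has no atoms, or that none of the groups in \textup{(M2)} has a finite orbit in $X$. Then $\nu_n\to m_X$ vaguely.
\end{cor}

\begin{cor}\label{cor2}
Let $\mu$ be a Zariski dense probability measure with $\int\|g\|^\tau\mu(dg)<\infty$ for some $\tau>0$, and let $x\in X$. Then $\mu^{*n}*\delta_x\to m_X$ vaguely if, and only if, $\Gamma_\mu x$ is infinite. In particular, if $\Lambda$ has infinite covolume and $\Gamma_\mu x$ is infinite, then $\mu^{*n}*\delta_x(\mathcal C)\to0$ for every compact $\mathcal C$.
\end{cor}

For lattices, Corollary~\ref{cor2} is \cite[Theorem 1.1]{BH2}. That paper also gives rates of convergence, which our method does not.

Let us describe the proof informally. A single step maps functions vanishing at infinity to functions vanishing at infinity, so no mass can come back from infinity in boundedly many steps. Hence limit points of the shifted sequences $(\nu_{n-j})_{j\ge0}$ are laws of walks started at time $-\infty$, and these replace stationary measures. There are two tasks.
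\begin{enumerate}
\item We show that these limits do not concentrate on small balls or in the thin part of $X$. This uses Lyapunov functions as in \cite{EM,BQ1}. The one for the thin part goes back to Gelander, Levit and Margulis \cite{GLM}, who use a special measure that is bi-invariant under a maximal compact subgroup. The passage from pairs of points to balls follows \cite{BH1}.
\item We show that such limits are invariant, by a version of the exponential drift of \cite{BQ1}. As in \cite{EL}, we branch the walk at one time only and need no local limit theorem. The new points are that we resample a bounded block of steps and keep all other steps, and that we find the branching time by a covering argument. Neither requires invariance under time shifts.
\end{enumerate}

\section{Preliminaries}

\emph{The group.} We write $gv$ for $\Ad(g)v$. Fix a Cartan decomposition $G=K\exp(\mf a^+)K$. Let $P$ be the associated minimal parabolic subgroup, $\mf p$ its Lie algebra and $\mf u$ the nilradical of $\mf p$. We equip $\g$ with the scalar product given by the Killing form and the Cartan involution, so that $\|g^{-1}\|=\|g\|\ge1$. Transposition $g\mapsto{}^tg$ is the anti-automorphism that inverts $K$ and fixes $\exp\mf a$. For $g=kak'$, let $\Delta(g)$ be the minimum of $\alpha(\log a)$ over the simple restricted roots $\alpha$. Every Zariski dense subgroup contains a finitely generated Zariski dense subgroup \cite[Theorem 3]{Ti}.

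A \emph{representation} is an invariant subspace of a tensor power of $\g$. The letter $F$ always denotes a non-trivial irreducible representation, $[F]$ its projective space and $F^+$ its highest restricted weight space. For $\xi=kP\in G/P$ put $F_\xi=kF^+$. When $w\in G$ acts on $F$, we write $\hat w$ for this operator divided by its norm. If $w_n=k_na_nk_n'$ satisfies $\Delta(w_n)\to\infty$ and $k_nP\to\xi$, then the norm of $w_n$ on $F$ tends to infinity and every limit point of $\hat w_n$ has image $F_\xi$.

Two representations are of special importance. For $F=\g$ we write $V_\xi$ instead of $F_\xi$. This is an abelian subalgebra consisting of nilpotent elements, and each $g\in G$ maps $V_\xi$ onto $V_{g\xi}$ by a similarity. The second is the irreducible representation $E$ generated by the line $E^+=\bigwedge^{\dim\mf u}\mf u$. The map $\xi\mapsto E_\xi$ embeds $G/P$ into $[E]$, and the ratio of the two largest singular values of $g$ on $E$ is $e^{\Delta(g)}$.

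\emph{The space.} Fix $\rho\in(0,1)$ so small that $\exp$ is a diffeomorphism on the ball of radius $4\rho$, that
\begin{equation}\label{bch}
\|\log(e^ve^{-v'})\|\le2\|v-v'\|\qquad\text{for }\|v\|,\|v'\|\le\rho,
\end{equation}
and that the Zassenhaus lemma holds in the following form (\cite[Theorem 8.16]{Ra}, see also \cite{GLM}): for every discrete subgroup $\Lambda'$, the set $\{v:\|v\|<\rho,\ e^v\in\Lambda'\}$ lies in a nilpotent subalgebra of $\g$. Here ``nilpotent'' refers to the abstract Lie algebra, so that every line is a nilpotent subalgebra. Put
\[
\iota(x)=\rho\wedge\inf\{\|v\|:v\ne0,\ e^vx=x\},\qquad d(x,y)=\rho\wedge\inf\{\|v\|:e^vx=y\}.
\]
Both functions are continuous, $\iota$ is positive, and $d$ is symmetric and vanishes only on the diagonal. Applying $g$ changes either of them by a factor of at most $\|g\|$. If $\Lambda$ is a lattice, the sets $\{\iota\ge r\}$, $r>0$, are compact \cite[Theorem 1.12]{Ra}.

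\emph{Entrance laws.} From now on $\M$ is admissible. The family of its transposes is admissible as well, because $S^{-1}S$ and $SS^{-1}$ generate conjugate groups. An \emph{$n$-step product} is a product of $n$ independent random elements whose laws belong to $\M$.

An \emph{entrance law} on a locally compact second countable $G$-space consists of measures $\beta_1,\beta_2,\ldots\in\M$ and probability measures $\lambda_0,\lambda_1,\ldots$ on that space with $\lambda_{j-1}=\beta_j*\lambda_j$. On a compact space the entrance laws form a compact set, and there is one for every sequence $(\beta_j)$. Given $(\beta_j)$, we let $b=(b_j)_{j\geq1}$ be independent with laws $\beta_j$ and write $w_n=b_1\cdots b_n$. By Furstenberg's martingale argument \cite{Fu}, the probability measures
\[
\lambda_b^j:=\lim_{n\to\infty}b_{j+1}\cdots b_n\lambda_n
\]
exist almost surely. The measure $\lambda_b^j$ depends only on $(b_i)_{i>j}$, and we have $\E\lambda_b^j=\lambda_j$ and $\lambda_b:=\lambda_b^0=w_j\lambda_b^j$.

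\emph{Leafwise measures.} Let a vector group $V$ act in a Borel way, with discrete stabilizers, on a standard probability space $(Z,\lambda)$. The leafwise measures $\sigma(z)$ are Radon measures on $V$, defined up to positive factors. They depend measurably on $z$ and are natural under isomorphisms. Let $\Sigma(z)$ be the closed group of translations that preserve $\sigma(z)$ up to a factor, and let $U(z)$ be its identity component. We use two facts \cite[Propositions 4.2 and 4.3]{BQ1}.
\begin{enumerate}
\item[(L1)] There is a conull set on which $0\in\supp\sigma(z)$ and such that, whenever $z$ and $v\cdot z$ both belong to it, $\sigma(v\cdot z)$ is proportional to the translate of $\sigma(z)$ by $-v$.
\item[(L2)] The conditional measures of $\lambda$ given $U(z)$ are $U(z)$-invariant.
\end{enumerate}
Finally, Ratner's theorem \cite{Rat} states, for an arbitrary discrete $\Lambda$, that a probability measure on $X$ which is invariant and ergodic under a connected unipotent subgroup is carried by a single closed orbit of its stabilizer.

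\section{Proofs}

We begin with products of random matrices. The next two lemmas adapt arguments of Furstenberg \cite{Fu}, Guivarc'h--Raugi \cite{GR} and Goldsheid--Margulis \cite{GM} to varying laws.

\begin{lem}\label{nonconc}
No entrance law on $[F]$ charges a proper subspace. Moreover, for each $\eps>0$ there are $l\ge1$ and $\gamma>0$ such that
\begin{equation}\label{angle}
\PP\big(\|Agf\|\ge\gamma\|A\|\,\|gf\|\big)\ge1-\eps
\end{equation}
for every $l$-step product $g$, every $f\in F$ and every endomorphism $A$ of $F$.
\end{lem}

\begin{proof}
Suppose that some entrance law charges a proper subspace, and let $r$ be the least dimension for which this happens. Let $t$ be the supremum of $\lambda_0([W])$ over all entrance laws and all $W$ of dimension $r$. By compactness and upper semicontinuity, some entrance law attains $t$. For this law put $\mathcal F_j=\{W:\dim W=r,\ \lambda_j([W])=t\}$.

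Intersections of distinct members of $\mathcal F_j$ are null, so $|\mathcal F_j|\le1/t$. Shifts of entrance laws are entrance laws, so the maximality of $t$ gives $g^{-1}\mathcal F_{j-1}\subseteq\mathcal F_j$ for $\beta_j$-almost every $g$, and hence for all $g\in S_j:=\supp\beta_j$. For large $j$ the cardinalities are constant and the inclusion is an equality. Then $S_j^{-1}S_j$ preserves the non-empty finite set $\mathcal F_j$. By (M2) and connectedness, $G$ preserves each of its members, which contradicts irreducibility.

Suppose that \eqref{angle} fails for $l=k$ and $\gamma=1/k$, for every $k$, with data $g=b_1\cdots b_k$, $f_k$ and $A_k$, where $\|A_k\|=1$. Along a subsequence, $A_k\to A$ and the laws of $b_{j+1}\cdots b_k[f_k]$, $j\geq0$, converge to an entrance law. It satisfies $\lambda_0([\ker A])\ge\eps$, a contradiction.
\end{proof}

\begin{lem}\label{contr}
Let $\beta_1,\beta_2,\ldots\in\M$ and write $w_n=k_na_nk_n'$. Almost surely, $\Delta(w_n)\to\infty$ and $k_nP$ converges to a point $\xi_b$. If $\xi_b^j$ denotes the corresponding limit for $(b_i)_{i>j}$, then $\xi_b=w_j\xi_b^j$. For every non-zero $f\in F$, almost surely $f\not\perp F_{\xi_b}$.
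\end{lem}

\begin{proof}
We first note that for every representation, say of dimension $D$, and for $l\ge D^2$, the operators in $S_1\cdots S_l$ have the same linear span as those in $G$. Here the $S_j$ are supports of arbitrary members of $\M$. Indeed, let $\mathcal E_j$ be the span of $S_1\cdots S_j$, so that $\mathcal E_{j+1}=\sum_{g\in S_{j+1}}\mathcal E_jg$. If the dimension does not increase at this step, then $\mathcal E_j$ is right invariant under $S_{j+1}S_{j+1}^{-1}$ and hence under $G$. It is then the span of $G$, and so are all later $\mathcal E_i$.

Choose an entrance law $(\beta_j,\lambda_j)$ on $[F]$. Let $A$ be a limit point of $\hat w_n$, along a subsequence for which $\lambda_n\to\lambda'$. The measure $\lambda'$ is the first term of an entrance law, so it charges no proper subspace, and $\lambda_b=A\lambda'$. Thus all limit points of $\hat w_n$ have the same image, namely the span $W_b$ of $\supp\lambda_b$. In the same way we obtain spaces $W_b^j$ with $W_b=w_jW_b^j$. By Kolmogorov's zero--one law, $r=\dim W_b$ is almost surely constant.

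Now take $F=E$. We claim that $r=1$. Choose $l$ as above for $E\otimes E$. Along a subsequence, $\lambda_n\to\lambda'$, $\beta_{n+i}\to\beta_i'$ for all $i$, and
\[
\big(\hat w_n,\ b_{n+1}\cdots b_{n+l},\ (\lambda_b^{n+l},W_b^{n+l})\big)\longrightarrow\big(A,\ g,\ (\lambda'',W'')\big)\quad\text{in law.}
\]
The three components of the limit are independent, $g$ has law $\beta_1'*\cdots*\beta_l'$, and $\lambda''$ is carried by the $r$-dimensional space $W''$. Since $\E[g\lambda'']=\lambda'$, almost surely $g\lambda''$ does not charge $\ker A$. We may therefore pass to the limit in $w_n\lambda_n\to\lambda_b=w_{n+l}\lambda_b^{n+l}$. This shows that $Ag\lambda''=A\lambda'$ almost surely and that $A\lambda'$ has the law of $\lambda_b$. In particular, $A$ has rank $r$.

Fix typical $A$, $\lambda''$ and $W''$. For almost every $g$, the map $Ag\colon W''\to\im A$ is an isomorphism taking $\lambda''$ to $A\lambda'$. The latter measure charges no proper subspace of $\im A$, so its stabilizer in $\mathrm{PGL}(\im A)$ is compact by Furstenberg's lemma \cite[Section 3.2]{Zi}. Consequently there are Euclidean structures on $W''$ and $\im A$ for which almost every $Ag|_{W''}$ is a similarity.

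To be a similarity or zero is a system of linear conditions on $g\otimes g$. By the choice of $l$, it holds for all $g\in G$, and hence for all limits of scalar multiples of elements of $G$. These limits include $h_1\pi h_2$, where $h_1,h_2\in G$ and $\pi$ is the orthogonal projection onto the line $E^+$. By irreducibility we can arrange that $Ah_1\pi h_2|_{W''}\ne0$. This is a similarity of rank one, so $r=1$.

It follows that $\Delta(w_n)\to\infty$, that $k_nP\to\xi_b$ where $E_{\xi_b}=W_b$, and that $\xi_b=w_j\xi_b^j$. For general $F$ we now know that $W_b=F_{\xi_b}$. Since $\E\lambda_b=\lambda_0$ does not charge $f^\perp$, the last assertion follows.
\end{proof}

\begin{lem}\label{transv}
For every nilpotent subalgebra $\mf n\subseteq\g$ there is $g\in G$ with $\mf n\cap g\mf p=0$.
\end{lem}

\begin{proof}
The algebraic hull of $\mf n$ is nilpotent. It is therefore a direct sum $\mf t\oplus\mf v$, where $\mf t$ is the central subalgebra of its semisimple elements and $\mf v$ is the subalgebra of its nilpotent elements. Parabolic subalgebras contain the Jordan components of their elements. So it suffices to show that each of $\mf v\cap g\mf p=0$ and $\mf t\cap g\mf p=0$ holds on a dense open subset of $G$.

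The algebra $\mf v$ lies in the nilradical of a minimal parabolic subalgebra \cite{BT}, and thus meets every opposite one trivially. For $\mf t$, decompose $E\otimes\mathbb C$ into $\mf t$-weight spaces. By irreducibility and analyticity, for $g$ in a dense open set the line $gE^+$ has a non-zero component in each of them. An element of $\mf t\cap g\mf p$ preserves this line, so it acts on $E$ as a scalar. As $\g$ is simple, it is zero.
\end{proof}

For a non-zero subspace $\mf l\subseteq\g$, let $m(g,\mf l)=\min\{\|gv\|:v\in\mf l,\ \|v\|=1\}$, and let $J(g,\mf l)$ be the Jacobian of $g\colon\mf l\to g\mf l$.

\begin{lem}\label{expand}
There are $N\ge1$ and $s_0>0$ such that, for $0<s\le s_0$ and every $N$-step product $w$,
\begin{equation}\label{mom}
\E\,m(w,\mf n)^{-s}\le1-s/2,\qquad\E\,J(w,\mf l)^{-s}\le1-s/2
\end{equation}
for all nilpotent subalgebras $\mf n\ne0$ and all subspaces $0\ne\mf l\ne\g$. Moreover, there are $C,c>0$, depending on $s$, such that for all $n$ and all $n$-step products $w$
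\begin{equation}\label{growth}
\E\,J(w,\mf l)^{-s}\le Ce^{-cn},\qquad\E\,\|w\|^{-s}\le Ce^{-cn}.
\end{equation}
\end{lem}

\begin{proof}
Let $Y$ be the disjoint union of the compact $G$-space of all such $\mf n$ and that of all such $\mf l$. Put $\phi=\log m$ on the first and $\phi=\log J$ on the second. Then $\phi$ is continuous, $|\phi(g,y)|\le\dim\g\cdot\log\|g\|$, and $\phi(gh,y)\ge\phi(g,hy)+\phi(h,y)$. Let $g_1,g_2,\ldots$ be independent with laws $\mu_i\in\M$, and put $\phi_n=\phi(g_n\cdots g_1,y)$.

\textbf{Step 1: $\phi_n\to\infty$ almost surely.} Apply Lemma~\ref{contr} to the transposes: ${}^t(g_n\cdots g_1)=k_na_nk_n'$ with $\Delta(a_n)\to\infty$ and $k_nP\to\xi=kP$. In every representation we have $\|g_n\cdots g_1f\|=\|a_nk_n^{-1}f\|$.

A generator of $\bigwedge^{\dim\mf l}\mf l$ is not $G$-fixed, because $\mf l$ is not an ideal. It therefore has a component $f\ne0$ in some non-trivial irreducible summand $F$. Almost surely $f\not\perp F_\xi$, and so $J(g_n\cdots g_1,\mf l)\to\infty$.

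For $v\in\g$, the norm $\|a_nk_n^{-1}v\|$ is at least $e^{\Delta(a_n)}$ times the length of the orthogonal projection of $v$ onto $k_n\mf u$. So it remains to show that $\mf n\cap k\mf u^\perp=0$ almost surely. The spaces $k\mf u^\perp$, $k\in K$, are exactly the minimal parabolic subalgebras. By Lemma~\ref{transv}, $\mf n$ lies in a complement $\mf n'$ of one of them. Let $f$ be the orthogonal projection onto $E$ of a generator of $\bigwedge^{\dim\mf u}\mf n'$. Then $\mf n'\cap k\mf u^\perp=0$ if and only if $f\not\perp kE^+$. Hence $f\ne0$, and Lemma~\ref{contr} applies.

\textbf{Step 2: for some $N$, $\E\phi_N\ge1$ for all $y$ and $(\mu_i)$.} We combine compactness with Kesten's argument \cite{Ke}. On the compact space $\M^{\mathbb N}\times Y$, let $Q$ be the Feller kernel that moves $z=((\mu_i),y)$ to $((\mu_{i+1}),g_1y)$. The functions $e_n(z)=\E\phi_n$ are continuous, and they satisfy $|e_n|\le Cn$ and $e_{n+k}\ge e_n+Q^ne_k$. Cutting time into blocks of length $k$ and averaging over the $k$ offsets gives
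\[
e_n\ge\frac1k\sum_{i<n}Q^ie_k-C'k.
\]
Suppose that for each $n$ there is $z_n$ with $e_n(z_n)<1$. A limit point $\pi$ of $\frac1n\sum_{i<n}\delta_{z_n}Q^i$ is then $Q$-invariant, and $\pi(e_k)\le0$ for all $k$.

Start the chain from $\pi$, so that the states and the steps form a stationary sequence. By Step~1, the event $\{\phi_n\ge1\text{ for all }n\ge n_0\}$ has positive probability for some $n_0$. By Birkhoff's theorem, with positive probability its time shifts occur with positive density. Let $t_1<t_2<\cdots$ be every $n_0$-th of these times. Superadditivity gives $\phi_n\ge\phi_{t_1}+\#\{i:t_i\le n-n_0\}$ for large $n$. Thus $\liminf\phi_n/n$ is non-negative almost surely and positive with positive probability. By (M1) the variables $\phi_n/n$ are uniformly integrable, so $\pi(e_n)>0$ for large $n$. This is a contradiction.

Now \eqref{mom} follows from (M1) and $e^{-s\phi}\le1-s\phi+s^2\phi^2e^{s|\phi|}$. We take $s_0$ so small that also $s_0\dim\g\le\tau$. Iteration yields the first bound in \eqref{growth}, and the second follows by taking for $\mf l$ a line.
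\end{proof}

We can now construct the Lyapunov functions. Put $u_s(x,y)=d(x,y)^{-s}+\iota(x)^{-s}$.

\begin{lem}\label{lyap}
For $0<s\le s_0$ there are $C,c>0$ such that, for all $n$, all $n$-step products $w$ and all $x,y\in X$,
\[
\E\,\iota(wx)^{-s}\le Ce^{-cn}\iota(x)^{-s}+C,\qquad\E\,u_s(wx,wy)\le Ce^{-cn}u_s(x,y)+C.
\]
\end{lem}

\begin{proof}
Split the vectors $v\ne0$ with $e^vx=x$ into those with $\|v\|<\rho$, which lie in a nilpotent subalgebra $\mf n_x\neq0$, and the others. This gives
\[
\iota(gx)^{-s}\le m(g,\mf n_x)^{-s}\iota(x)^{-s}+(\|g\|/\rho)^s.
\]
Next let $x\ne y$. By \eqref{bch}, the equation $e^vx=y$ has at most one solution with $\|v\|<\iota(x)/4$. Let $v$ be this solution if it exists, and any non-zero vector otherwise. Then
\[
d(gx,gy)^{-s}\le m(g,\R v)^{-s}d(x,y)^{-s}+(4\|g\|/\iota(x))^s.
\]
By \eqref{mom}, for $N$-step products both $f=\iota^{-s}$ and, if $L$ is a large constant, $f=d^{-s}+L\iota^{-s}$ satisfy $\E\,f\circ w\le qf+C$ with some $q<1$. Iterate this, and use $f\circ g\le\|g\|^sf$ for the fewer than $N$ remaining steps.
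\end{proof}

The heart of the proof is the following rigidity theorem for entrance laws.

\begin{thm}\label{key}
Let $(\beta_j,\lambda_j)$ be an entrance law on $X$ such that $\sup_j\iint u_s\,d\lambda_j\,d\lambda_j<\infty$ for some $s\in(0,s_0]$. Then $\Lambda$ is a lattice and $\lambda_0=m_X$.
\end{thm}

\begin{proof}
Let $\PP$ be the law of $(b,x)\in G^{\mathbb N}\times X$, where $x$ has conditional law $\lambda_b$ given $b$. Put $x_j=w_j^{-1}x$. Given $b$, the point $x_j$ has law $\lambda_b^j$. Therefore
\begin{equation}\label{indep}
(b_1,\ldots,b_j)\quad\text{is independent of}\quad\big((b_i)_{i>j},\,x_j\big).
\end{equation}
Write $V_b=V_{\xi_b}$ and $V_b^j=V_{\xi_b^j}$. Let $\sigma(b,x)$ be the leafwise measures of $\lambda_b$ for the action of $V_b$ by $v\cdot x=e^vx$. They are jointly measurable, as one sees by identifying $V_b$ with $\g^+$ through a Borel section $G/P\to K$. We regard them as Radon measures on $\g$. We normalize them by $\int\psi\,d\sigma=1$, where $\psi\geq0$ is a fixed continuous function with compact support and $\psi(0)>0$. Define $\sigma^j$ in the same way from $\lambda_b^j$ and $V_b^j$. By naturality, almost surely
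\begin{equation}\label{equiv}
V_b=w_jV_b^j,\qquad\sigma(b,x)\propto(w_j)_*\sigma^j(b,x_j).
\end{equation}
In Steps 1--4 we show that the group $\Sigma(b,x)\subseteq V_b$ is almost surely non-discrete. Step~5 concludes the proof.

\textbf{Step 1: pairs of points separate.} For given $b$ put
\[
D_n(x,\tilde x)=\|w_n\|\,d(w_n^{-1}x,w_n^{-1}\tilde x).
\]
Then $D_0=d$ and $D_n\le\|b_n\|^2D_{n-1}$. By Fatou's lemma, Lemma~\ref{lyap} and the hypothesis, $\E\iint d^{-s}\,d\lambda_b^n\,d\lambda_b^n$ is bounded in $n$. Independence and \eqref{growth} give $\E\iint D_n^{-s}\,d\lambda_b\,d\lambda_b\le Ce^{-cn}$. By the Borel--Cantelli lemma there is a constant $c_1>0$ such that, almost surely,
\begin{equation}\label{sep}
\lambda_b\otimes\lambda_b(D_n\le1)\le e^{-c_1n}\qquad\text{for all large }n.
\end{equation}

We also need a covering estimate. Let $\delta<\rho$. A set of $D_{n-1}$-diameter at most $\delta$ is mapped by $w_{n-1}^{-1}$ into a set $\{e^vy:\|v\|\le\delta/\|w_{n-1}\|\}$. Subdividing this ball of $\g$ and using \eqref{bch}, we can split the set into at most $e^{\kappa_n}$ pieces of $D_n$-diameter at most $\delta$. Here $e^{\kappa_n}=C_0\|b_n\|^{2\dim\g}$, and $C_0\geq1$ depends only on $\dim\g$. By (M1) and the strong law of large numbers, there is a constant $C_1$ such that, almost surely,
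\begin{equation}\label{slln}
\textstyle\sum_{n\le M}\kappa_n^2\le C_1^2M\qquad\text{for all large }M.
\end{equation}
Fix $\vartheta\in(0,\frac12)$ with $H(\vartheta)+C_1\sqrt\vartheta<c_1$, where $H(\vartheta)=-\vartheta\log\vartheta-(1-\vartheta)\log(1-\vartheta)$.

\textbf{Step 2: resampling and good times.} Suppose that $Z=\{(b,x):\Sigma(b,x)\text{ is discrete}\}$ has probability $p>0$. Put $\eps=p\vartheta/100$ and take $l,\gamma$ from Lemma~\ref{nonconc} for $F=\g$. Choose $R\ge1$ such that every $1$-step and every $l$-step product has norm at most $R$ with probability at least $1-\eps$.

By Lusin's theorem there are $\delta_0\in(0,\rho)$ and a compact set $\K\subseteq Z$ with $\PP(Z\setminus\K)\le\eps$ and the following properties. It lies in the conull set of (L1), the map $\sigma$ is vaguely continuous on it, and
\begin{equation}\label{gap}
\Sigma(b,x)\text{ contains no }v\text{ with }0<\|v\|\le\delta_0,\qquad(b,x)\in\K.
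\end{equation}
Put $\delta=\delta_0R^{-4}$.

For $n\ge1$, let $b'$ be obtained from $b$ by replacing $b_{n+1},\ldots,b_{n+l}$ with independent copies. Put
\[
g=b_{n+1}\cdots b_{n+l},\qquad g'=b'_{n+1}\cdots b'_{n+l},\qquad h=w_ng'g^{-1}w_n^{-1}.
\]
By \eqref{indep}, $(b',hx)$ has law $\PP$. By \eqref{equiv} with $j=n+l$, almost surely $h$ maps $V_b$ onto $V_{b'}$ by a similarity and
\begin{equation}\label{move}
\sigma(b',hx)\propto h_*\sigma(b,x).
\end{equation}
In particular, $(b',hx)\in Z$ if and only if $(b,x)\in Z$. The ratio of the similarity is $\|w_ng'z\|/\|w_ngz\|$, where $z$ is a unit vector of $V_b^{n+l}$. Both $g$ and $g'$ are independent of $(w_n,V_b^{n+l})$, so \eqref{angle} applies to numerator and denominator.

Call $b'$ \emph{suitable} for $(b,x)$ if \eqref{move} holds, $(b',hx)\in\K$, the norms of $b_n$, $g$ and $g'$ are at most $R$, and $h|_{V_b}$ is a similarity with ratio in $[\gamma R^{-2},\gamma^{-1}R^2]$. We have shown that the probability that $(b,x)\in Z$ and $b'$ is not suitable is at most $6\eps$.

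Call $n$ \emph{good} for $(b,x)$ if $b'$ is suitable with conditional probability at least $3/4$, and \emph{bad} otherwise. Then $\PP(Z\cap\{n\text{ is bad}\})\le24\eps$. By Markov's inequality, the set
\[
\Omega_M=\{(b,x)\in\K:\text{at most $\vartheta M$ of the times $1,\ldots,M$ are bad}\}
\]
has probability at least $p-\eps-24\eps/\vartheta\ge p/2$. So with probability at least $p/4$, its section $\Omega_{M,b}\subseteq X$ satisfies $\lambda_b(\Omega_{M,b})\ge p/4$. We can therefore fix a sequence $b$ for which this holds for infinitely many $M$, and for which \eqref{sep}, \eqref{slln} and the convergence in Lemma~\ref{contr} hold. Let $\K_b\subseteq X$ be the section of $\K$.

\textbf{Step 3: for each $r\in(0,\delta)$ there are $x,\tilde x\in\K_b$ with $d(x,\tilde x)\le r$ and a time $n$, good for both, with $D_{n-1}(x,\tilde x)\le\delta<D_n(x,\tilde x)$.} Suppose that this is false. Cover $\K_b$ by finitely many, say $L_r$, Borel sets of $d$-diameter at most $r$. Partition $\Omega_{M,b}$ according to these sets and according to the set $I\subseteq\{1,\ldots,M\}$ of bad times. Since $|I|\le\vartheta M$, there are at most $L_re^{H(\vartheta)M}$ classes.

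We refine each class successively for $n=1,\ldots,M$, so that after stage $n$ all its pieces have $D_n$-diameter at most $\delta$. If $n\notin I$, no refinement is needed, by our supposition. If $n\in I$, we split each piece into at most $e^{\kappa_n}$ pieces. By \eqref{slln} and the Cauchy--Schwarz inequality, $\sum_{n\in I}\kappa_n\le C_1\sqrt\vartheta\,M$ for large $M$. In the end we have a partition of $\Omega_{M,b}$ into at most $L_re^{(H(\vartheta)+C_1\sqrt\vartheta)M}$ sets of $D_M$-diameter at most $\delta<1$. Another application of Cauchy--Schwarz yields
\[
\lambda_b\otimes\lambda_b(D_M\le1)\ge(p/4)^2L_r^{-1}e^{-(H(\vartheta)+C_1\sqrt\vartheta)M}
\]
for infinitely many $M$. This contradicts \eqref{sep}.

\textbf{Step 4: the drift.} Take $x,\tilde x,n$ as in Step~3. As $n$ is good, $\|b_n\|\le R$ and $\delta<D_n(x,\tilde x)\le R^2\delta<\rho$. Hence $w_n^{-1}\tilde x=e^uw_n^{-1}x$ for a vector $u$ with
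\[
\delta<\|w_n\|\,\|u\|\le R^2\delta.
\]
By \eqref{angle}, with probability at least $\frac12-\eps>0$ the resampled sequence $b'$ is suitable for both points and satisfies $\|w_ng'g^{-1}u\|\ge\gamma\|w_n\|\,\|g'g^{-1}u\|$. Fix such a $b'$. Then
\[
h\tilde x=e^vhx,\qquad v=w_ng'g^{-1}u,\qquad\gamma R^{-2}\delta\le\|v\|\le R^4\delta=\delta_0.
\]
Now let $r\to0$. Since $\delta<D_n(x,\tilde x)\le r\prod_{i\le n}\|b_i\|^2$ and $b$ is fixed, we have $n\to\infty$, and so $b'\to b$. Along a subsequence, the following hold.
\begin{itemize}
\item The points $x$ and $\tilde x$ converge to a common limit $x_\infty\in\K_b$.
\item The maps $h|_{V_b}$ converge to an injective linear map $T\colon V_b\to\g$.
\item We have $v\to v_\infty$ with $0<\|v_\infty\|\le\delta_0$. Moreover $v_\infty\in V_b$, because $v$ is the image of a bounded vector under $\hat w_n$.
\item We have $(b',hx)\to(b,y)\in\K$ and $(b',h\tilde x)\to(b,e^{v_\infty}y)\in\K$.
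\end{itemize}
We pass to the limit in \eqref{move} for $x$ and for $\tilde x$, using the continuity of $\sigma$ on $\K$. The normalizing constants converge because $0\in\supp\sigma(b,x_\infty)$. We obtain
\[
\sigma(b,y)\propto T_*\sigma(b,x_\infty)\propto\sigma(b,e^{v_\infty}y).
\]
By (L1), $v_\infty\in\Sigma(b,y)$, contrary to \eqref{gap}. Hence $\PP(Z)=0$, that is, $U(b,x)\ne0$ almost surely.

\textbf{Step 5: conclusion.} Let $\omega(b,x)$ be the limit of the averages of $\delta_{e^vx}$ over large balls of $U(b,x)$ centred at $0$. By (L2) and the pointwise ergodic theorem, almost surely this limit exists and is an ergodic $\exp U(b,x)$-invariant probability measure whose support contains $x$. Moreover $\E\,\omega=\lambda_0$. By Ratner's theorem, $\omega(b,x)$ is the invariant probability measure on the closed orbit of $x$ under the stabilizer of $\omega(b,x)$. The Lie algebra $\mf l$ of this stabilizer contains $U(b,x)$, so $\mf l\neq0$.

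Let $\vol\omega<\infty$ be the volume of the orbit for the right invariant Riemannian metric. By \eqref{bch}, the map $v\mapsto e^vx$ is injective on $\{\|v\|<\iota(x)/4\}$. Hence $\vol\omega\ge c_0\,\iota(x)^{\dim\g}$, where $c_0>0$ depends only on $G$.

Define $\omega^n$ and $\mf l^n$ in the same way from $((b_i)_{i>n},x_n)$. Since $w_n\colon V_b^n\to V_b$ is a similarity, \eqref{equiv} gives $\omega=w_n\omega^n$ and $\mf l=w_n\mf l^n$. Therefore
\[
\vol\omega=J(w_n,\mf l^n)\vol\omega^n\ge c_0\,J(w_n,\mf l^n)\,\iota(x_n)^{\dim\g}.
\]
By \eqref{indep} and \eqref{growth}, $\E[J(w_n,\mf l^n)^{-s};\ \mf l\ne\g]\le Ce^{-cn}$. By hypothesis, $\E\,\iota(x_n)^{-s}$ is bounded. On the event $\{\mf l\ne\g\}$ the right-hand side thus tends to infinity in probability, while the left-hand side is finite and independent of $n$. So $\mf l=\g$ almost surely, and $\omega$ is a $G$-invariant probability measure. It follows that $\Lambda$ is a lattice and $\lambda_0=\E\,\omega=m_X$.
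\end{proof}

It remains to deal with atoms. For any sequence of step laws, put $f_n(y)=\nu_n(\{y\})$ and $q_n=\|f_n\|_2^2$, with the norm of $\ell^2(X)$. If $w$ has law $\mu_n*\cdots*\mu_{k+1}$, then $f_n=\E[wf_k]$ pointwise, where $(wf)(y)=f(w^{-1}y)$. Expanding the square gives
\begin{equation}\label{l2}
\E\|wf_k-f_n\|_2^2=q_k-q_n.
\end{equation}
In particular, $q_n$ decreases to a limit $q_\infty$.

\begin{proof}[Proof of Theorem~\ref{main}]
Since $m_X$ has no atoms, \eqref{atoms} is necessary. Assume now that \eqref{atoms} holds. Lemma~\ref{lyap}, Markov's inequality and Fatou's lemma give
\begin{equation}\label{thin}
\limsup_{n\to\infty}\nu_n(\iota<r)\le Cr^{s_0}.
\end{equation}
We claim that every ball $B=\{z:d(y,z)<r\}$ with $r\le\rho/4$ satisfies
\begin{equation}\label{ball}
\limsup_{n\to\infty}\nu_n(B)\le Cr^{s_0/2},
\end{equation}
where $C$ does not depend on $y$ or $r$.

Fix $t>0$ and $k$. Write $\nu_k=\nu'+\nu''$, where $\nu'$ consists of the atoms of mass greater than $t$, and let $w$ be as in \eqref{l2}. For each atom $z$ of $\nu'$, \eqref{l2} shows that $\PP(f_n(wz)\le t/2)\le4(q_k-q_\infty)/t^2$. By \eqref{atoms}, $f_n\le t/2$ on $B$ for large $n$. Hence
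\[
\limsup_{n\to\infty}\E[w\nu'(B)]\le4(q_k-q_\infty)/t^2.
\]
For the second part, the Cauchy--Schwarz inequality and \eqref{bch} give
\[
\big(\E[w\nu''(B)]\big)^2\le\iint\PP\big(d(wx,w\tilde x)<4r\big)\,\nu''(dx)\,\nu''(d\tilde x).
\]
The diagonal contributes at most $t$. Off the diagonal, the upper limit of the integrand as $n\to\infty$ is at most $Cr^{s_0}$, by Lemma~\ref{lyap}. Letting $n\to\infty$, then $k\to\infty$ and finally $t\to0$ proves \eqref{ball}.

Let $\lambda_0$ be a vague limit point of $(\nu_n)$. Along a subsequence, $\nu_{n-j}\to\lambda_j$ vaguely and $\mu_{n-j+1}\to\beta_j\in\M$ for every $j$. If $\varphi$ is continuous and vanishes at infinity, then so does $\varphi(g\,\cdot)$, and it depends continuously on $g$ in the supremum norm. Therefore $\lambda_{j-1}=\beta_j*\lambda_j$, and all $\lambda_j$ have the same total mass $\theta$.

The sets in \eqref{thin} and \eqref{ball} are open, so these bounds hold for every $\lambda_j$. It follows that $\sup_j\iint u_s\,d\lambda_j\,d\lambda_j<\infty$ for $s=s_0/4$. If $\theta>0$, then Theorem~\ref{key}, applied to $(\lambda_j/\theta)$, shows that $\Lambda$ is a lattice and $\lambda_0=\theta m_X$. So $\lambda_0=0$ if $\Lambda$ is not a lattice. If $\Lambda$ is a lattice, \eqref{thin} shows that $(\nu_n)$ is tight, and $\theta=1$. In both cases $\lambda_0=m_X$.
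\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
If $\nu_0$ has no atoms, then neither has any $\nu_n$. For the second case, suppose that \eqref{atoms} fails, and put $\pi_n=\sum_yf_n(y)^2\delta_y$. Along a subsequence, $\mu_{n+1}\to\mu\in\M$, $\pi_n\to\pi$ and $\pi_{n+1}\to\pi'$ vaguely, and the finite measure $\pi$ has an atom.

The total variation norm of $g\pi_n-\pi_{n+1}$ is at most $2\|gf_n-f_{n+1}\|_2$. By \eqref{l2}, its $\mu_{n+1}$-average tends to zero. Hence $g\pi=\pi'$ for all $g\in S=\supp\mu$. Thus $S^{-1}S$ permutes the finitely many heaviest atoms of $\pi$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
If $\Gamma_\mu x$ is finite, then clearly $\nu_n=\mu^{*n}*\delta_x$ does not converge to $m_X$. Assume that $\Gamma_\mu x$ is infinite.

We first show that $\{\mu^{*k}\}$ is admissible for some $k$. Let $S=\supp\mu$ and let $H_k$ be the group generated by $S^{-k}S^k$. Then $H_k\subseteq H_{k+1}$, and $g^{-1}H_kg\subseteq H_{k+1}$ for $g\in S$. So the Zariski closure of $\bigcup_k\Ad H_k$ is normalized by $\Gamma_\mu$. It contains $\Ad(S^{-1}S)$, and hence the image of the commutator subgroup of $\Gamma_\mu$, which is Zariski dense. Finitely many elements of $\bigcup_kH_k$ therefore generate a Zariski dense group, and some $H_k$ is Zariski dense.

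By Theorem~\ref{main}, applied to the initial laws $\nu_0,\ldots,\nu_{k-1}$, it now suffices to prove \eqref{atoms}. Suppose that $f_n(y_n)\ge t>0$ for all $n$ in an infinite set $I$, with $y_n$ in a fixed compact set. By \eqref{l2}, for $n\in I$ the point $gy_n$ is an atom of $\nu_{n+1}$ with $\mu$-probability tending to $1$. Since $\Lambda$ is countable, $\mu$ is purely atomic.

Let $S_0$ be the set of atoms of $\mu$. It generates a dense subgroup $\Gamma$ of $\Gamma_\mu$. Let $\Gamma_0\supseteq[\Gamma,\Gamma]$ be the normal closure of $S_0^{-1}S_0$ in $\Gamma$. By \eqref{l2}, $\|gf_n-f_{n+1}\|_2\to0$ for each $g\in S_0$. Elements of $\Gamma_0$ are words in $S_0^{\pm1}$ with exponent sum zero, so $\|gf_n-f_n\|_2\to0$ for each $g\in\Gamma_0$. Consequently, for every finite $T\subseteq\Gamma_0$ and all large $n\in I$ we have $f_n>t/2$ on $Ty_n$, and hence
\begin{equation}\label{small}
|Ty_n|<2/t.
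\end{equation}

Choose a finitely generated Zariski dense subgroup $H\subseteq\Gamma_0$. Taking for $T$ a word ball of radius $\lceil2/t\rceil$ in $H$, we see that $|Hy_n|<2/t$ for large $n\in I$. These points $y_n$ are thus fixed by the intersection $H'$ of all subgroups of $H$ of index less than $2/t$. The group $H'$ has finite index in $H$, so it is finitely generated and Zariski dense.

The fixed points of $H'$ form a closed discrete set. Indeed, if $y$ and $e^vy$ are fixed and $v$ is small, then $gv=v$ for each generator $g$, whence $v=0$. So there is a point $y$ with $y_n=y$ for infinitely many $n\in I$, and $\Gamma_0y$ is finite by \eqref{small}.

Finally, fix $g\in S_0$. The group $\Gamma/\Gamma_0$ is generated by $g$, and $\nu_n$ is carried by $g^n\Gamma_0x$. Hence $\Gamma_0y=g^n\Gamma_0x$ for two different values of $n$. It follows that $\Gamma x$ is a finite union of translates of $\Gamma_0y$. Then $\Gamma_\mu x=\Gamma x$ is finite, a contradiction.
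\end{proof}

\section{Examples}

In all the examples, $G=\mathrm{SL}_2(\R)$.

\begin{exa}[Steps of varying size]
Let $\mu^{(t)}$ be the uniform distribution on the three matrices
\[
\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
For every sequence $t_n\in[\frac1{10},\frac12]$, every discrete subgroup $\Lambda$ and every $x\in X$, we have $\mu^{(t_n)}*\cdots*\mu^{(t_1)}*\delta_x\to m_X$. Indeed, these matrices generate a Zariski dense group, which is non-discrete by Shimizu's lemma since $t^2<1$. It is therefore dense in $G$ and has no finite orbit, so Corollary~\ref{cor1} applies.
\end{exa}

The next example explains why \eqref{atoms} is a local condition.

\begin{exa}[A travelling atom]
Let $\Gamma$ be a lattice freely generated by $g_1,g_2$, and let $\Lambda$ be the kernel of the homomorphism $\Gamma\to\mathbb Z$ sending both generators to $1$. Let $\mu=\frac12(\delta_{g_1}+\delta_{g_2})$, and let $x_0$ be the identity coset. Then $\mu^{*n}*\delta_{x_0}$ is the Dirac mass at $g_1^nx_0$, which leaves every compact set. Although $\mu$ is not symmetric, Corollary~\ref{cor2} gives $\mu^{*n}*\delta_x\to0$ for every $x$ with infinite $\Gamma$-orbit.
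\end{exa}

Finally, neither (M2) nor the compactness of $\M$ can be omitted from Theorem~\ref{main}.

\begin{exa}
Let $m_K$ be the Haar probability measure of $K=\mathrm{SO}(2)$, and let $g\notin K$. Put $\mu_{2n-1}=\delta_g*m_K$ and $\mu_{2n}=m_K*\delta_{g^{-1}}$. The support of each $\mu_n$ generates $G$. For $\nu_0=\delta_x$ and $n\ge1$, the measure $\nu_n$ has no atoms, and yet $\nu_{2n}=m_K*\delta_x$. So (M2) cannot be weakened to Zariski density of each $\mu_n$.

For the second claim, let $\mu_n=(1-2^{-n})\delta_e+2^{-n}\mu^{(1/2)}$ and $\nu_0=m_K*\delta_x$. The supports are all equal and satisfy (M2), and no $\nu_n$ has atoms. However, $\nu_n\ge\prod_{i\ge1}(1-2^{-i})\,\nu_0$ for all $n$, so $\nu_n$ does not converge to $m_X$.
\end{exa}

\end{document}
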